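# On Relativistic Membranes with Triple Junctions and Quadruple Points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the Cauchy problem for clusters of timelike minimal hypersurfaces in Minkowski space. The faces meet along free triple junctions according to Young's law, and in $\mathbb R^{1,3}$ four junctions may meet in a quadruple point. We prove short time existence and geometric uniqueness for all compact compatible data. We also prove that the flat triple junction and the flat tetrahedral cone are globally stable under small compactly supported perturbations. For the proof we write the cluster over a fixed cone, with a tangential part determined by the normal part, and commute the resulting equation with the scaling vector field only.

## 1 Introduction

A relativistic membrane is a timelike hypersurface of Minkowski space which is stationary for the volume. Such hypersurfaces describe thin domain walls, cf. [23], and they solve the quasilinear wave equation $H=0$. For a single membrane the Cauchy problem is well understood. We refer to Milbredt [17] for its geometric formulation, and to Ai, Ifrim and Tataru [2] and Moschidis and Rodnianski [19] for rough data. Brendle [5] and Lindblad [16] showed that a hyperplane is globally stable, and Allen, Andersson and Isenberg [3] treated higher codimension. Recently, Hou, Yin and Yuan [12] obtained long time solutions outside a fixed obstacle with a Neumann condition.

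In a theory with more than two vacua the walls form networks, cf. [11]. We therefore consider timelike hypersurfaces $M^i\subset\mathbb R^{1,n+1}$, $n\ge2$, with constant tensions $\gamma^i>0$. They satisfy
$$H_{M^i}=0,\tag{1.1}$$
and they meet in threes along timelike junctions $\Sigma$, where
$$\partial M^1=\partial M^2=\partial M^3=\Sigma,\tag{CC}$$
$$\gamma^1\nu^1+\gamma^2\nu^2+\gamma^3\nu^3=0.\tag{AC}$$
Here $\nu^i$ is the outer unit conormal. The position of $\Sigma$ is unknown, and (AC) is Young's law in the rest frame of the junction. For $n=2$ we also allow six faces and four junctions to meet in a quadruple point. This admits both singularities that occur in soap films, cf. [22]. Informally, our result is the following.

**Theorem 1.1 (Existence and stability for membrane clusters).** *Every compact cluster which, together with its velocity, fulfills the compatibility conditions has a unique evolution under (1.1), (CC), (AC) for a short time. If the data are a small compactly supported perturbation of a flat triple junction or of a flat tetrahedral cone, the evolution exists for all time and converges to the cone in $C^1$.*

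For strings, $n=1$, the equations are linear in conformal coordinates, and junctions were studied by Copeland, Kibble and Steer [7]. Bellettini, Novaga and Orlandi [4] introduced a weak solution concept. For $n\ge2$ we know of no published existence theorem with junctions, local or global.

Our starting point is the treatment of surface diffusion by Garcke and Gößwein [10], which builds on Depner, Garcke and Kohsaka [9]. They write the cluster over a reference cluster and let the normal displacements determine the tangential ones. The junction conditions then belong to a symmetric form on functions with $\sum\gamma^iu^i=0$, and Schauder estimates for weak solutions follow by localization. Three obstacles have to be overcome in our setting.

First, the tangential part in [10] is built from traces, so it is unbounded on $L^2$ and does not fit a wave energy. We replace traces by values at mirror points, as in the hodograph transformation of Kinderlehrer, Nirenberg and Spruck [13], and by averages near a quadruple point.

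Second, the theories of Shibata and Kikuchi [20] and Koch [15] for non-linear Neumann problems need smooth boundaries. At a quadruple point the faces have corners, and the junction conditions are not independent. Like Dafermos and Hrusa [8], we differentiate in time and recover spatial regularity from elliptic estimates. We close these estimates in $C^{1,\alpha}$, using the rigidity of the tangent cone.

Third, junctions destroy most of the vector fields used for the hyperplane, and on the tetrahedral cone only time translation and scaling remain. We use hyperboloidal coordinates, cf. [14, 21, 24], with the logarithm of the scale as time. Then all non-linear terms carry an integrable factor.

Section 2 fixes notation and function spaces. In Section 3 we parametrize the problem and state the main results. Section 4 derives the equation and its linearization, and Section 5 contains the linear estimates. In Section 6 we solve the non-linear equation and return to the geometric problem.

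## 2 Preliminaries

### 2.1 Notation

Minkowski space has coordinates $(t,x)$ and the metric $\langle\cdot,\cdot\rangle$ of signature $(-,+,\dots,+)$. A *model cone* $\mathbf C\subset\mathbb R^{n+1}$ is one of the following.

- (P) A hyperplane.
- (Y) Three distinct half-hyperplanes with a common boundary.
- (T) Only for $n=2$: the six sectors spanned by pairs of four pairwise independent unit vectors $\omega_1,\dots,\omega_4$, where different sectors meet only in $0$ or in a common ray $\mathbb R_+\omega_k$.

Each face has a tension $\gamma^i$ and a unit normal $N^i$. The cone is *balanced* if (AC) holds on each junction. In case (T), $\vartheta<\pi$ is the largest angle of a sector.

Let $\mathbf C$ be balanced. A family of functions $u=(u^i)$ on the faces is *compatible* if at each point of a junction there is a vector $W$ with $u^i=N^i\cdot W$. Near a given junction we orient $N^i$ as the rotation of $\nu^i$ by $\pi/2$. Compatibility then means $\sum\gamma^iu^i=0$, and $W$ is unique in the normal plane of the junction. A vector-valued map is *matching* if its values from different faces agree on the junctions.

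Our reference cluster is
$$\Gamma=(\mathbb R\times\mathbf C)\cap\{t^2-|x|^2=1,\ t>0\}.$$
Its faces are totally geodesic in hyperbolic space. We put $o=(1,0)$, $r=\operatorname{dist}(\cdot,o)$ and $\Gamma_R=\{r<R\}$. Integrals over $\Gamma$ include the weights $\gamma^i$, and $(\cdot,\cdot)$ is the $L^2$ product. Vectors at $\sigma\in\Gamma$ are measured by their components in an orthonormal frame $E_0=\sigma,E_1,\dots,E_n,N$. Rotations about a junction identify the three adjacent faces near it and preserve $r$. Points identified in this way are *mirror points*.

In case (T) we use Poincaré coordinates $z\in\mathbf C$ near $o$, normalized to be isometric at $o$. In these coordinates the Dirichlet integral is the Euclidean one. Conditions at $o$ are void in the cases (P) and (Y). Constants may change from line to line.

### 2.2 Function Spaces

Fix $\alpha\in(0,1)$. All spaces are taken on each face separately, and Hölder norms are suprema over unit balls. We set
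$$V=\{u\in H^1(\Gamma):u\text{ compatible}\},\qquad \mathcal X'=V\cap W^{1,\infty},\qquad \mathcal X=V\cap C^{1,\alpha}.$$
The space $\mathcal Y\subset V^*$ consists of the functionals
$$\zeta\mapsto\int_\Gamma F\cdot\nabla\zeta+f_0\zeta,\qquad F\in C^\alpha\cap L^2,\quad f_0\in L^\infty\cap L^2 .$$
In case (T) we require $F(o)=0$ and allow $f_0=O(r^{\alpha-1})$ near $o$. The norm is the infimum over all representations. For a function of a time variable $s$ with values in a space $Z$, the norm of $C^kZ$ is the supremum of the $Z$-norms of the derivatives up to order $k$.

On each face $\partial_r$ is tangent to the boundary and $\operatorname{div}\partial_r\ge n-1$. Integration by parts gives Hardy's inequality
$$\|\nabla u\|_{L^2}\ge\tfrac{n-1}2\|u\|_{L^2}.\tag{2.1}$$

We use the classical Schauder estimates in the following form, cf. [1] and [18, Chapter 6]. Consider a system $\operatorname{div}(A\nabla U-F)=f_0$ satisfying the Legendre condition on a ball or a half ball. On the flat boundary impose Dirichlet conditions for some components and natural conditions for the others. Suppose $A,F\in C^{l,\alpha}$ and $f_0\in C^{l-1,\alpha}$, or $f_0\in L^\infty$ if $l=0$. Then $H^1$ solutions are of class $C^{l+1,\alpha}$ on smaller balls, with an estimate by the data and $\|U\|_{L^2}$. By difference quotients, this also raises the regularity of $C^{1,\alpha}$ solutions of quasilinear systems.

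**Definition 2.1 (Timelike clusters).** Let $I$ be an interval. A function on an open subset of $I\times\mathbf C$ is of class $\mathcal A$ if it is smooth up to the boundary on each face. In case (T) we exempt the line $x=0$, and ask there only for local bounds
$$|\partial_t^k\nabla^jf|\le C_{k,j}\,(1+|x|^{1+\alpha-j}),\qquad k,j\ge0 .$$
The best constant for $k+j\le l$ is $\|f\|_{\mathcal A^l}$. In the other cases this symbol denotes the $C^l$ norm.

A *timelike cluster* is a set $M$, with constant tensions on its faces, which is locally the image of bi-Lipschitz charts $(t,x)\mapsto(t,\Xi(t,x))$ with $\Xi\in\mathcal A$ and $|\partial_t\Xi|<1$. It is a *solution* if (1.1) and (AC) hold.

The next result trades time regularity for space regularity.

**Proposition 2.2 (Ehrling-type lemma).** *There is $k_0\in\mathbb N$ with the following property. If $u:(-\infty,s_1]\to\mathcal X$ is smooth and vanishes for $s\le-1$, then for all $j\ge0$ and $\varepsilon>0$*
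$$\|u\|_{C^{j+2}\mathcal X'}\le\varepsilon\|u\|_{C^j\mathcal X}+C_{\varepsilon,j}\|u\|_{C^{j+k_0}V}.$$
*The constant does not depend on $s_1$.*

*Proof.* It suffices to consider $j=0$. Averaging over small balls gives
$$\|u\|_{\mathcal X'}\le C\|u\|_{\mathcal X}^\theta\|u\|_V^{1-\theta},\qquad\theta=\frac n{n+2\alpha}.\tag{2.2}$$
Choose $k_0$ with $k_0(1-\theta)>2$. Take a mollifier supported in $(0,1)$ whose moments of order $1,\dots,k_0-1$ vanish. Write $u=\sum_{k\ge0}u_k$, where $u_0$ is the mollification in $s$ at scale $1$, and $u_k$ is the difference of those at scales $2^{-k}$ and $2^{1-k}$. For $i\le2$ we have
$$\|\partial_s^iu_k\|_{\mathcal X}\le C2^{ki}\|u\|_{C^0\mathcal X},\qquad\|\partial_s^iu_k\|_V\le C2^{k(i-k_0)}\|u\|_{C^{k_0}V}.$$
Apply (2.2), sum over $k$, and use Young's inequality. ∎

## 3 Parametrization, Compatibility Conditions, Main Results

Fix a balanced cone $\mathbf C$ and a future directed unit timelike vector $\mathbf e$, which will be normal to the initial hyperplane.

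In case (T) we first lift compatible affine functions to matching fields. Put $N^{kl}=\omega_k\times\omega_l/|\omega_k\times\omega_l|$. Compatible constants are then the antisymmetric arrays with $\sum_l\gamma^{kl}u^{kl}=0$. They correspond to the cycles of the complete graph on four nodes, which form a space of dimension three. Hence they are the functions $N\cdot a$, $a\in\mathbb R^3$, and we lift them to the constant fields $a$.

A compatible linear function $u$ determines vectors $W_k\perp\omega_k$ by $N^i\cdot W_k=u^i(\omega_k)$. Its lift is the piecewise linear field with $\omega_k\mapsto W_k$. These functions form a space $\mathcal J$ of dimension eight.

For a flux $\Phi=(\Phi_1,\dots,\Phi_n)$ with covectors $\Phi_j$, we call $\Phi(o)$ *balanced* if $\sum\gamma^i\Phi^i(o)\nu^i=0$ for each of the four junctions.

**Lemma 3.1 (The tangential part).** *There is a linear operator $\mathcal W$ from functions on $\Gamma$ to $\mathbb R^{1,n+1}$-valued fields with the following properties.*

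1. *$N\cdot\mathcal Wu=u$, and $\langle\mathcal Wu,\mathbf e\rangle=0$ on $\Gamma_8$.*
2. *$\mathcal W$ is bounded on $L^2$ and $L^\infty$. It maps $V$, $\mathcal X'$ and $\mathcal X$ boundedly to matching fields of the same regularity. In case (T) the 1-jet of $\mathcal Wu$ at $o$ depends only on that of $u$, and modulo $\partial_t$ it is the lift of this jet.*
3. *$\mathcal W$ commutes with all functions of $r$ which are constant on $\Gamma_1$. The $L^2$ and $H^1$ bounds hold with any non-negative weight of this kind.*
4. *If $\Phi\in C^\alpha\cap L^2$ is balanced at $o$ and $\Theta\in L^\infty\cap L^2$, then $\zeta\mapsto\int\Phi\cdot\nabla\mathcal W\zeta+\Theta\cdot\mathcal W\zeta$ lies in $\mathcal Y$, with the corresponding bound.*

*Proof.* For each junction $E$ let $W_E$ be a linear map from $\mathbb R^3$ to the normal plane of $E$, such that $N^i\cdot W_E(u)=u^i$ for compatible triples. Put
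$$(\mathcal W_0u)^i=u^iN^i+\sum_E\chi_E\,\big(W_E(u)\cdot\nu^i\big)\nu^i,$$
where $W_E$ acts on the values of $u$ at the three mirror points. The cut-off $\chi_E$ is invariant under rotations about $E$ and equals one on $E$. In case (Y) it is supported within distance one of $E$ and has bounded derivatives. In case (T) it is supported within distance $c\min(r,1)$, with $c$ small, and $|\nabla^j\chi_E|\le C_j\min(r,1)^{-j}$.

For compatible $u$ we have $\mathcal W_0u=W_E(u)$ on $E$. This is the relation $\boldsymbol\mu=\mathcal T\boldsymbol\rho$ of [9, 10]. In the cases (P) and (Y) we take $\mathcal W=\mathcal W_0$.

In case (T) let $u_1,\dots,u_{11}$ be a basis of the compatible affine functions consisting of homogeneous functions, with lifts $w_a$. Choose smooth $\pi_a$, supported in the open faces and in $\frac12<|z|<1$, with $\int\pi_au_b\,dz=\delta_{ab}$. Let $\chi$ be a radial cut-off which equals one near $o$ and is supported in $\Gamma_{1/4}$. Set
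$$Pu(z)=\chi(z)\sum_aw_a\Big(\frac z{|z|}\Big)\int\pi_a(z')\,u(|z|z')\,dz',\qquad\mathcal Wu=Pu+\mathcal W_0(u-N\cdot Pu).$$
Then $\mathcal Wu_a=w_a$ near $o$. The kernel of $P$ is smooth away from $o$, is supported in $|z|/2\le|z'|\le|z|$, and is homogeneous of degree $-2$ near $o$.

After rescaling, $\mathcal W$ is therefore bounded from each dyadic annulus, slightly enlarged, to that annulus. This holds in all the norms in question and uniformly in the scale, and it gives the $L^2$ and $L^\infty$ bounds. For the other bounds we first subtract a compatible affine function. For $\mathcal X$ we subtract the Taylor polynomial at $o$, and for $\mathcal X'$ the value $u(o)$. For $V$ we subtract the best compatible constant on the annulus and use Poincaré's inequality.

Finally, in all cases we add a multiple of $\partial_t$, cut off outside $\Gamma_9$, to make $\mathcal Wu$ orthogonal to $\mathbf e$ on $\Gamma_8$. Since $\partial_t$ is tangent to all faces, 1 and 2 follow. Property 3 holds because $P$ acts within $\Gamma_1$ and mirror points have the same $r$.

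Property 4 needs an argument only near $o$ in case (T). Write $\Phi=\chi\Phi(o)+\tilde\Phi$. As $\Phi(o)$ is balanced, the first term can be integrated by parts without boundary terms, and it contributes a bounded $f_0$. Next, $\nabla\mathcal W\zeta$ consists of three kinds of terms: values of $\nabla\zeta$ at mirror points, values of $\zeta$ there with factors $O(r^{-1})$, and integrals of $\zeta$ against a kernel $O(r^{-3})$. Since $\tilde\Phi=O(r^\alpha)$, transposition gives $F\in C^\alpha$ with $F(o)=0$ and $f_0=O(r^{\alpha-1})$. ∎

Next we choose a foliation. Let $G$ be smooth and compactly supported on $[0,\infty)$, with $0\le G(\lambda)\le\lambda$, $|G'|\le1$, and $G(\lambda)=\lambda$ on a long initial interval. Put
$$g(\sigma)=-G\big(\log(-\langle\sigma,\mathbf e\rangle)\big),\qquad B=-\nabla g,\qquad\tau=e^{s+g(\sigma)} .$$
As $-\langle\sigma,\mathbf e\rangle=\cosh\operatorname{dist}(\sigma,\mathbf e)$, the field $B$ has compact support and $\sup|B|<1$. The points $\tau\sigma$ fill the part of $\mathbb R\times\mathbf C$ inside the future light cone.

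We take the initial interval so long that $\tilde t:=-\langle\tau\sigma,\mathbf e\rangle$ equals $e^s$ on $\Gamma_8$. So the slices $\{s=\text{const}\}$ are flat over $\Gamma_8$ and are hyperboloids far out. For a fixed $\kappa\in(0,\frac{n+1}2)$ our parametrization is
$$X_\varphi(s,\sigma)=\tau\sigma+\tau^{1-\kappa}\,\mathcal W\varphi(s,\sigma),\qquad\varphi(s)\in V.\tag{3.1}$$
Condition (CC) is built into (3.1).

Over $\Gamma_8$ we use the linear coordinates $(\tilde t,x)$, and we use $y=x/\tilde t\in\mathbf C$ as a coordinate on $\Gamma_8$. A cluster $(\tilde t,x+w_0(\tilde t,x))$ then becomes $y\mapsto y+\eta(s,y)$ with $\eta=e^{-s}w_0(e^s,e^sy)$. The cluster (3.1) becomes $y\mapsto y+e^{-\kappa s}\varpi\mathcal W\varphi$ with $\varpi=e^{(1-\kappa)g}$.

**Lemma 3.2 (Reparametrization).** *Let $I\subset[-1,1]$ and $l\ge2$. Let $\eta\in\mathcal A$ be matching, supported in $I\times\Gamma_6$ and small in $\mathcal A^{l+3}$. Then there is $\varphi\in C^\infty(I;\mathcal X)$, supported in $\Gamma_7$, such that $X_\varphi(s,\cdot)$ parametrizes the same faces as $y+\eta(s,y)$. Moreover $\|\varphi\|_{C^l\mathcal X}\le C\|\eta\|_{\mathcal A^{l+3}}$, and $\varphi(s)=0$ whenever $\eta(s)=0$.*

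*Proof.* Consider the Banach space of matching $C^{1,\alpha}$ fields $\beta$ which vanish outside $\Gamma_7$ and are tangent to all faces. They are tangent to the junctions, and in case (T) they vanish at $o$. For small $\beta$, the map $\mathrm{id}+\beta$ is a diffeomorphism of each face. The operator
$$Q\eta=\eta-\varpi\mathcal W(\varpi^{-1}N\cdot\eta)$$
maps matching $C^{1,\alpha}$ fields vanishing outside $\Gamma_7$ into this space.

The map $(s,\beta)\mapsto\eta(s,\cdot)\circ(\mathrm{id}+\beta)$ is smooth with values in $C^{1,\alpha}$, and its derivatives up to order $l$ are bounded by $C\|\eta\|_{\mathcal A^{l+3}}$. Indeed, its $k$-th derivative in $\beta$ is $\nabla^k\eta(y+\beta)[\beta_1,\dots,\beta_k]$, and the factors $\beta_i=O(r)$ compensate the growth of $\nabla^k\eta$. So
$$\beta=-Q\big(\eta\circ(\mathrm{id}+\beta)\big)$$
has a unique small solution, which is smooth in $s$. With $\varphi=e^{\kappa s}\varpi^{-1}N\cdot\eta\circ(\mathrm{id}+\beta)$, this equation says $\beta+\eta\circ(\mathrm{id}+\beta)=e^{-\kappa s}\varpi\mathcal W\varphi$. ∎

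Position and velocity formally determine all higher time derivatives, and these have to respect the junction conditions. We express this as follows.

**Definition 3.3 (Compatibility conditions).** A *compatible datum* is a timelike cluster $M_0$, defined for small $|t|$, such that $H$ and $\sum\gamma^i\nu^i$ vanish at $t=0$ together with all their time derivatives.

Two clusters have the *same Cauchy data* if they coincide at $t=0$, tensions included, and corresponding faces of their time slices have distance $o(t)$, locally uniformly as $t\downarrow0$.

At each quadruple point of the data we assume
$$\alpha<\pi/\vartheta-1,\tag{3.2}$$
where $\vartheta$ is measured in the rest frame of the point.

**Theorem 3.4 (Short time existence and geometric uniqueness).** *Let $M_0$ be a compatible datum with compact time slices. Then for some $T>0$ there is a solution on $[0,T]$ with the Cauchy data of $M_0$. Two solutions with compact time slices and the same Cauchy data coincide as long as both exist.*

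**Theorem 3.5 (Global stability of balanced cones).** *Let $\mathbf C$ be balanced and $\varepsilon>0$. There are $l\in\mathbb N$ and $\delta_1>0$ with the following property. Let $M_0=\{(t,x+w_0(t,x)):|t|\le1,\ x\in\mathbf C\}$ be a compatible datum, where $w_0$ is supported in $|x|\le1$ and $\delta:=\|w_0\|_{\mathcal A^l}\le\delta_1$. Then there is a solution*
$$M=\{(t,x+w(t,x)):t\ge0,\ x\in\mathbf C\},\qquad w\in\mathcal A,$$
*with the Cauchy data of $M_0$, and*
$$|w|+|\partial w|\le C\delta(1+t)^{-\frac{n-1}4+\varepsilon}\quad\text{everywhere},$$
$$|w|+(1+t)|\partial w|\le C\delta(1+t)^{-\frac{n-1}2+\varepsilon}\quad\text{for }|x|\le t/2 .$$
*On bounded time intervals $M$ agrees with $\mathbb R\times\mathbf C$ outside a compact set. It is the only solution with this property and these Cauchy data.*

**Remark 3.6 (On the hypotheses).** The compatibility conditions are necessary for a solution of class $\mathcal A$. They restrict the data only at the singular set. For example, they hold if the cluster is at rest near that set, is a balanced cone near each quadruple point, satisfies (AC), and has mean curvature vanishing to infinite order on the junctions. In that case the formal time derivatives vanish to infinite order on the junctions, and Borel's lemma gives $M_0$.

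For equal tensions, (3.2) reads $\alpha<0.644\ldots$, and the cone has Jacobi fields of homogeneity $\pi/\vartheta<2$. So $C^2$ regularity should not be expected at a quadruple point. We do not treat data of finite regularity, perturbations with unbounded support, or higher junctions for $n\ge3$.

## 4 Linearization

Put $\psi=\mathcal W\varphi$. The derivatives of the displacement $\tau^{1-\kappa}\psi$ along $E_0,\dots,E_n$ are $p_\mu=\tau^{-\kappa}q_\mu(\psi)$, where
$$q_0(\psi)=(\partial_s+1-\kappa)\psi,\qquad q_j(\psi)=(\nabla_j+B_j\partial_s)\psi .$$
Let $p^\top$ be the tangential part of $p$, viewed as an endomorphism. The volume density $\sqrt{-\det\langle E_\mu+p_\mu,E_\lambda+p_\lambda\rangle}$ equals
$$1+\operatorname{tr}p^\top+\tfrac12\big((\operatorname{tr}p^\top)^2-\operatorname{tr}(p^\top p^\top)\big)+\tfrac12\Big(\sum_j(N\cdot p_j)^2-(N\cdot p_0)^2\Big)+L_3(p),$$
where $L_3(p)=O(|p|^3)$ is smooth near $0$.

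**Lemma 4.1 (The tangential terms drop out).** *Let $w$ be a matching displacement of $\mathbb R\times\mathbf C$ which is $C^1$ on each face, and let $\xi$ be a matching Lipschitz field with compact support. The terms with $p^\top$ displayed above do not contribute to the first variation of $\sum\gamma^i\operatorname{vol}$ at $w$ in the direction $\xi$.*

*Proof.* In tangential components their variation is $\partial_\mu\xi^\mu+\partial_\lambda w^\lambda\partial_\mu\xi^\mu-\partial_\lambda w^\mu\partial_\mu\xi^\lambda$. For piecewise smooth fields this is the divergence of $\xi^\mu+\xi^\mu\partial_\lambda w^\lambda-\xi^\lambda\partial_\lambda w^\mu$. The boundary term on a junction $\Sigma$ is
$$(\xi\cdot\nu^i)(1+\operatorname{div}_\Sigma w)-(\partial_{\xi^\Sigma}w)\cdot\nu^i,$$
where $\xi^\Sigma$ is the part of $\xi$ tangent to $\Sigma$. This is linear in $\nu^i$, with coefficients common to the three faces. So the weighted sum vanishes by (AC). The general case follows by approximation in $H^1$, since the line $x=0$ has zero capacity in case (T). ∎

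We set
$$\varrho=e^{-\kappa s},\qquad d=n+1-2\kappa>0,\qquad m=(n-\kappa)(1-\kappa)>-\tfrac{(n-1)^2}4,$$
and $K^\mu(s,\sigma,q)=\tau^\kappa(\partial L_3/\partial p_\mu)(\tau^{-\kappa}q)$. Then $K$ is a gradient in $q$. For $s\ge-2$ and small $q$,
$$K^\mu(s,\sigma,q)=\varrho^{-1}K^\mu(0,\sigma,\varrho q),\qquad|\partial_s^i\partial_q^lK^\mu|\le C_{i,l}\,\varrho\,|q|^{\max(2-l,0)}.\tag{4.1}$$

The flat volume element is $\tau^{n+1}ds\,d\sigma$. Let $v=\partial_s\varphi$ and $\zeta=N\cdot\xi$. By Lemma 4.1, the first variation at $X_\varphi$ in the direction $\tau^{\kappa-n}\xi$ is
$$\iint-v\zeta_s+(\nabla\varphi+Bv)\cdot(\nabla\zeta+B\zeta_s)+(dv+m\varphi)\zeta+K^\mu\cdot\big(q_\mu(\xi)-d\,\delta_{\mu0}\,\xi\big).\tag{4.2}$$
We restrict to $\xi=\mathcal W\zeta$ and define $\mathcal E(\varphi)(s)\in V^*$ by
$$\mathcal E(\varphi)(\zeta)=\partial_s\int_\Gamma\Pi\cdot\mathcal W\zeta+\int_\Gamma\Phi\cdot\nabla\mathcal W\zeta+\int_\Gamma\Theta\cdot\mathcal W\zeta,\tag{4.3}$$
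$$\Phi_j=(\nabla_j\varphi+B_jv)N+K^j,\qquad\Pi=vN-K^0-B_j\Phi_j,\qquad\Theta=(dv+m\varphi)N+(\kappa-n)K^0 .$$
Here $K$ is evaluated at $q_0=\mathcal Wv+(1-\kappa)\mathcal W\varphi$ and $q_j=\nabla_j\mathcal W\varphi+B_j\mathcal Wv$. Thus $\Phi,\Pi,\Theta$ are also defined if $v$ is an independent variable. In case (T) we add the vertex condition
$$\Phi(o)\text{ is balanced.}\tag{VC}$$

The linearization at $\varphi=0$ is obtained by dropping $K$. Where $B=0$, it reads $\varphi_{ss}+d\varphi_s+m\varphi-\Delta\varphi=0$. On the junctions, $\sum\gamma^i\varphi^i=0$ and the conormal derivatives agree.

## 5 Linear Analysis

We need two linear tools: an elliptic estimate up to the quadruple point, and an energy estimate for an implicit time discretization.

### 5.1 Jacobi Fields on the Tetrahedral Cone

Let $\mathcal R\subset\mathcal J$ be the three-dimensional space of infinitesimal rotations $z\mapsto N\cdot(a\times z)$. For equal tensions, the description of the linear Jacobi fields below is contained in [6].

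**Lemma 5.1 (Low eigenvalues).** *In case (T), consider the form $\sum\gamma^i\int|u'|^2$ on the compatible $H^1$ functions on $\mathbf C\cap S^2$. Its only eigenvalues $\lambda^2$ with $\lambda<\pi/\vartheta$ are $0$ and $1$. The eigenspaces are the compatible constants and $\mathcal R$.*

*Proof.* Orient each arc by $N\times z$. At a node, an eigenfunction satisfies $\sum\gamma^iu^i=0$ and has equal conormal derivatives. If $\lambda>0$, then $U=u'$ is therefore a non-zero continuous function on the network with $-U''=\lambda^2U$ and $\sum\gamma^i\partial_{\nu^i}U=0$. So $U$ is an eigenfunction of the same form on the continuous $H^1$ functions.

In that space, the functions vanishing at the four nodes have codimension four, and their Rayleigh quotient is at least $(\pi/\vartheta)^2$. By the min-max principle at most four eigenvalues lie below this number. The constants give the eigenvalue $0$. By (AC), the three coordinate functions give the eigenvalue $1$.

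Hence the only positive $\lambda<\pi/\vartheta$ is $1$, with multiplicity at most three. The elements of $\mathcal R$ are eigenfunctions for it. ∎

### 5.2 Schauder Estimates

Let $\mathcal X_0=\{\varphi\in\mathcal X:\nabla\varphi(o)\in\mathcal R\}$. In the cases (P) and (Y) this means $\mathcal X_0=\mathcal X$.

**Proposition 5.2 (The elliptic problem).** *Assume (3.2). Then $\varphi\mapsto(\nabla\varphi,\nabla\cdot)+(\varphi,\cdot)$ is an isomorphism $\mathcal X_0\to\mathcal Y$.*

*Proof.* The operator is bounded by Lemma 3.1(4), since $N\nabla\varphi(o)$ is balanced for $\varphi\in\mathcal X_0$. Let $\|f\|_{\mathcal Y}\le1$. The Lax–Milgram lemma gives a unique weak solution with $\|\varphi\|_V\le C$.

Near a junction we identify mirror points. Then $\sum\gamma^i\varphi^i$ solves a Dirichlet problem, and the differences $\varphi^i-\varphi^j$ solve conormal problems. The classical estimates therefore bound $\varphi$ in $C^{1,\alpha}$ on all unit balls. In case (T) this is uniform only away from $o$.

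Near $o$ we use Campanato's iteration on $U_\rho=\mathbf C\cap\{|z|<\rho\}$. If $\zeta\in V$ vanishes outside $U_\rho$, then
$$|(\nabla\varphi,\nabla\zeta)|\le C\rho^{1+\alpha}\|\nabla\zeta\|_{L^2}.$$
This follows from $F=O(r^\alpha)$, $f_0=O(r^{\alpha-1})$, Poincaré's inequality, and $\varphi\in L^p$ for all $p<\infty$.

Let $\bar\varphi$ be the compatible function of least Dirichlet energy on $U_\rho$ with the values of $\varphi$ on $|z|=\rho$. Then $\|\nabla(\varphi-\bar\varphi)\|_{L^2(U_\rho)}\le C\rho^{1+\alpha}$. Moreover, $\bar\varphi$ is a sum of terms $|z|^\lambda u_\lambda(z/|z|)$ with eigenfunctions $u_\lambda$, and the gradients of these terms are orthogonal on every $U_{\rho'}$. By Lemma 5.1, the excess $\mathsf e(\rho)=\min_{\theta\in\mathcal R}\|\nabla(\varphi-\theta)\|_{L^2(U_\rho)}$ satisfies
$$\mathsf e(\rho')\le(\rho'/\rho)^{\pi/\vartheta}\,\mathsf e(\rho)+C\rho^{1+\alpha},\qquad\rho'<\rho .$$
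By (3.2), iteration gives $\mathsf e(\rho)\le C\rho^{1+\alpha}$. Comparing consecutive dyadic scales and using Poincaré's inequality, we find bounded $\theta\in\mathcal R$ and $a\in\mathbb R^3$ with
$$\|\varphi-N\cdot a-\theta\|_{L^2(U_\rho)}\le C\rho^{2+\alpha}\quad\text{for all small }\rho .$$
Apply the classical estimates to $\rho^{-1-\alpha}(\varphi-N\cdot a-\theta)(\rho\,\cdot)$ on a fixed annulus. They bound this function in $C^{1,\alpha}$ uniformly in $\rho$. Hence $\varphi$ is bounded in $C^{1,\alpha}$ up to $o$, and $\nabla\varphi(o)=\theta$. ∎

### 5.3 The Energy Estimate

For $h>0$ write $u^-(s)=u(s-h)$ and $Du=(u-u^-)/h$. The variable $s$ remains continuous, so $D$ commutes with $\partial_s$, and $Du$ is the mean of $\partial_su$ over $[s-h,s]$.

**Lemma 5.3 (Energy estimate).** *Let $\mathfrak a,\mathfrak b,\mathfrak c$ be $s$-dependent, uniformly bounded bilinear forms on $L^2\times L^2$, $V\times L^2$ and $V\times V$. Assume that $\mathfrak a$ and $\mathfrak c$ are symmetric and uniformly coercive, and that $\|D\mathfrak a\|+\|D\mathfrak b\|+\|D\mathfrak c\|\le\omega(s)$. Let $u,\mathfrak f,\mathfrak g$ be continuous in $s$, vanish for $s\le-1$, and satisfy*
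$$D[\mathfrak a(Du,\zeta)-\mathfrak b(u,\zeta)]+\mathfrak b(\zeta,Du)+\mathfrak c(u,\zeta)+d\,(Du,\zeta)=\mathfrak f(\zeta)+(\mathfrak g,\zeta)$$
*for all $\zeta\in V$. Then $E[u](s)=\sup_{s'\le s}(\|Du\|_{L^2}+\|u\|_V)(s')$ satisfies*
$$E[u](s)\le C\sup_{s'\le s}\ h\sum_{j\ge0}\big(\|D\mathfrak f\|_{V^*}+\|\mathfrak g\|_{L^2}+\omega E[u]\big)(s'-jh).$$

*Proof.* Fix $s$, put $y=Du$ and test with $\zeta=y(s)$. The Cauchy–Schwarz inequality for $\mathfrak a$ and $\mathfrak c$ gives
$$D[\mathfrak a(y,\cdot)](y)\ge\tfrac12D[\mathfrak a(y,y)]+\tfrac12(D\mathfrak a)(y,y),$$
$$\mathfrak c(u,y)\ge\tfrac12D[\mathfrak c(u,u)]-\tfrac12(D\mathfrak c)(u^-,u^-).$$
We also have the identities
$$-D[\mathfrak b(u,\cdot)](y)+\mathfrak b(y,y)=-(D\mathfrak b)(u^-,y),\qquad\mathfrak f(y)=D[\mathfrak f(u)]-(D\mathfrak f)(u^-).$$
Since $d>0$, it follows that
$$D\big[\tfrac12\mathfrak a(y,y)+\tfrac12\mathfrak c(u,u)-\mathfrak f(u)\big]\le CE[u]\,\big(\omega E[u]+\|D\mathfrak f\|+\|\mathfrak g\|\big).$$
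Sum over the times $s'-jh$ and use $\|\mathfrak f(s')\|\le h\sum_j\|D\mathfrak f(s'-jh)\|$. Then take the supremum over $s'\le s$ and divide by $E[u](s)$. ∎

## 6 Non-linear Analysis

Both theorems will follow from one result for the equation with a source.

**Proposition 6.1 (Global solutions with a small source).** *Assume (3.2). There are $l_0\in\mathbb N$ and $\delta_0>0$ with the following property. Let $f\in C^\infty(\mathbb R;\mathcal Y)$ be supported in $[-1,1]$, with $\|f\|_{C^{l_0}\mathcal Y}\le\delta_0$. Then there is $\varphi\in C^\infty(\mathbb R;\mathcal X)$ which vanishes for $s\le-1$ and satisfies $\mathcal E(\varphi)=f$, (VC), and*
$$\|\varphi\|_{C^2\mathcal X}\le C\|f\|_{C^{l_0}\mathcal Y}.$$

We first solve (VC) and the spatial part of (4.3). Then we apply Rothe's method with estimates that are uniform in the step size.

### 6.1 The Spatial Problem

In case (T) write $\nabla\varphi(o)=\theta+\theta'$, with $\theta\in\mathcal R$ and $\theta'$ in a fixed complement of $\mathcal R$ in $\mathcal J$. Let $\Psi$ collect the four sums $\sum\gamma^i\Phi^i(o)\nu^i$. It is a smooth function of $\theta,\theta',\varphi(o),v(o)$.

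**Lemma 6.2 (Rigidity of the vertex).** *Let $s=0$. There is a smooth function $\ell(\theta,\varphi(o),v(o))$ such that near zero $|\Psi|$ is comparable to $|\theta'-\ell|$. At zero, $\ell$ vanishes together with its derivatives in $\theta$ and $\varphi(o)$. For general $s$ the same holds with $\varrho^{-1}\ell(\varrho\,\cdot)$.*

*Proof.* The derivative $p$ of the displacement at $o$ defines a piecewise linear image of $\mathbb R\times\mathbf C$. By Lemma 4.1, $\Psi$ vanishes if this image is stationary.

The image is the product of the timelike line through $\partial_t+p_0$ with a cone in the orthogonal complement of that line. We identify the complement with $\mathbb R^3$ by a boost. The four edge directions then define a smooth map of $(\nabla\varphi(o),\varphi(o),v(o))$ into $(S^2)^4$. By Lemma 3.1(2), its derivative in $\nabla\varphi(o)$ at zero is a multiple of the isomorphism $u\mapsto(W_k)_k$.

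Hence for small $\varphi(o),v(o)$ and each rotation close to the identity, exactly one small $\nabla\varphi(o)$ produces the rotated edges of $\mathbf C$. The image is then a Lorentz transform of $\mathbb R\times\mathbf C$, so it is stationary. This gives a three-dimensional manifold of zeros of $\Psi$, depending smoothly on $\varphi(o)$ and $v(o)$.

The derivative of $\Psi$ at zero consists of the sums $\sum\gamma^i(\partial_{\nu^i}\varphi+B\cdot\nu^i\,v)N^i$. It does not involve $\varphi(o)$. Its kernel in $\mathcal J$ consists of the functions with equal conormal derivatives on each junction, and by Lemma 5.1 this kernel is $\mathcal R$. So the manifold is a graph $\theta'=\ell$ with the stated derivatives. Since $\partial_{\theta'}\Psi(0)$ is injective, $|\Psi|$ and $|\theta'-\ell|$ are comparable. The last claim follows from (4.1). ∎

**Lemma 6.3 (The solution operator).** *There is a smooth map $\mathcal S(s,v,\tilde f)\in\mathcal X$, defined for $s\ge-2$ and $(v,\tilde f)$ in a fixed small ball of $\mathcal X'\times\mathcal Y$, such that $\varphi=\mathcal S(s,v,\tilde f)$ satisfies (VC) and*
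$$\int_\Gamma\Phi\cdot\nabla\mathcal W\zeta+(\varphi,\zeta)=\tilde f(\zeta)\quad\text{for all }\zeta\in V.\tag{6.1}$$
*All derivatives of $\mathcal S$ are bounded, and $\mathcal S(s,0,0)=0$.*

*Proof.* Let $s=0$, and let $\chi$ be a radial cut-off near $o$. For $\varphi_0\in\mathcal X_0$ put
$$\varphi=\varphi_0+\chi\,\ell\big(\nabla\varphi_0(o),\varphi_0(o),v(o)\big).$$
In the cases (P) and (Y) put $\varphi=\varphi_0$. By Lemma 6.2, $\Phi$ is a smooth function of $(\varphi_0,v)$ with values in the balanced fluxes in $C^\alpha\cap L^2$. By Lemma 3.1(4), the left side of (6.1) is then a smooth map into $\mathcal Y$. All its derivatives are bounded on a small ball. Its derivative in $\varphi_0$ at zero is the isomorphism of Proposition 5.2.

The implicit function theorem gives $\mathcal S(0,\cdot)$, with bounded derivatives on a smaller ball. By (4.1), for $Z=(v,\tilde f)$ we may take
$$\mathcal S(s,Z)=\varrho^{-1}\mathcal S(0,\varrho Z)=\int_0^1d_Z\mathcal S(0,\lambda\varrho Z)Z\,d\lambda .$$
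The last expression shows that the bounds are uniform in $s$. ∎

### 6.2 Construction of the Solution

We replace $\partial_s$ by $D$ in (4.3), also in $v$. More precisely, we look for $\varphi$, vanishing for $s\le-1$, such that
$$\varphi=\mathcal S(s,D\varphi,\tilde f),\qquad\tilde f(\zeta)=f(\zeta)+(\varphi,\zeta)-\int_\Gamma(D\Pi+\Theta)\cdot\mathcal W\zeta .\tag{6.2}$$
Below, $\delta$ is a small constant which does not depend on $h$.

**Lemma 6.4 (A priori estimates).** *Let $j\ge k_0+5$, and let $\varphi$ be a smooth solution of (6.2) on $(-\infty,s_1]$ with*
$$\|\varphi\|_{C^2\mathcal X}+\|f\|_{C^0\mathcal Y}\le\delta,\qquad\|\varphi\|_{C^{j-1}\mathcal X}+\|f\|_{C^{j+k_0+1}\mathcal Y}\le A .$$
*For $h\le h(j,A)$ we have $\|\varphi\|_{C^j\mathcal X}\le C(j,A)\|f\|_{C^{j+k_0+1}\mathcal Y}$, independently of $s_1$.*

*Proof.* *Step 1: the energy.* Put $k=j+k_0$ and $u=\partial_s^i\varphi$ with $i\le k$. Let $K^{\mu\lambda}=\partial K^\mu/\partial q_\lambda$ if $i\ge1$, and $K^{\mu\lambda}=0$ if $i=0$. With $\hat q(y,u)=(\mathcal Wy,\nabla\mathcal Wu+B\,\mathcal Wy)$ write
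$$\partial_s^iK^\mu=K^{\mu\lambda}\hat q_\lambda(Du,u)+\rho^\mu .$$
As $K$ is a gradient, the form
$$\int_\Gamma-yy'+(\nabla u+By)\cdot(\nabla u'+By')+muu'+K^{\mu\lambda}\hat q_\lambda(y,u)\cdot\hat q_\mu(y',u')$$
is symmetric. We split it as
$$-\mathfrak a(y,y')+\mathfrak b(u,y')+\mathfrak b(u',y)+\mathfrak c(u,u').$$
The form $\mathfrak a$ is coercive because $\sup|B|<1$, $K^{\mu\lambda}=O(\delta)$, and $\mathcal W$ is bounded on $L^2$. The form $\mathfrak c$ is coercive by (2.1). Differentiating (6.1) and (6.2) $i$ times gives the equation of Lemma 5.3, with $\omega\le C\varrho$ and
$$\mathfrak f=\partial_s^if-\int_\Gamma\rho^a\cdot\nabla_a\mathcal W(\cdot),\qquad\mathfrak g=\mathcal W^*\big(D(\rho^0+B_a\rho^a)+(n-\kappa)\partial_s^iK^0\big).$$
Here $a$ is summed from $1$ to $n$.

Let $E=\sum_{i\le k}E[\partial_s^i\varphi]$. It controls $\partial_s^iq$ in $L^2$ for $i\le k$. The remainder $\rho^\mu$ contains the term $(1-\kappa)K^{\mu0}\mathcal Wu$, to which we apply the product rule for $D$. For all its other terms we bound $D$ by the mean of $\partial_s$.

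By (4.1), each resulting term is $O(\varrho)$ times a product of factors $\partial_s^{i'}q$, each of order at most $k$ and of total order at most $k+1$. The same holds for $\partial_s^iK^0$. We estimate the highest factor in $L^2$. The others have order at most $(k+1)/2\le j-2$, so they are bounded in $L^\infty$ by $CA$. Hence
$$\|D\rho^\mu\|_{L^2}+\|\partial_s^iK^0\|_{L^2}\le C(j,A)\,\varrho E .$$
As $E$ is non-decreasing, Lemma 5.3 yields
$$E(s)\le C\|f\|_{C^{k+1}\mathcal Y}+C(j,A)\Big(hE(s)+\int_{-1}^s\varrho E\,ds'\Big).$$
The factor $\varrho$ is integrable. For small $h$, Gronwall's lemma gives
$$\|\varphi\|_{C^{j+k_0}V}\le C(j,A)\|f\|_{C^{k+1}\mathcal Y}.\tag{6.3}$$

*Step 2: the elliptic estimate.* Proposition 2.2 with $j-1$ in place of $j$, together with (6.3), gives $\|\varphi\|_{C^{j+1}\mathcal X'}\le C(j,A)$. So the derivatives of $(D\varphi,\tilde f)$ of order less than $j$ are bounded in $\mathcal X'\times\mathcal Y$. The derivative of order $j$ is bounded linearly by $\|\varphi\|_{C^{j+2}\mathcal X'}+\|f\|_{C^j\mathcal Y}$. The chain rule in (6.2) now gives
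$$\|\varphi\|_{C^j\mathcal X}\le C(j,A)\big(\|\varphi\|_{C^{j+2}\mathcal X'}+\|f\|_{C^j\mathcal Y}\big).$$
Apply Proposition 2.2 with small $\varepsilon$, absorb, and use (6.3). ∎

*Proof of Proposition 6.1.* Let $j_0=k_0+5$ and $l_0=j_0+k_0+1$, and fix a small $h$. The zero function solves (6.2) for $s\le-1$. Suppose that a smooth solution with $\|\varphi\|_{C^{j_0}\mathcal X}\le\delta/2$ exists for $s<s_*$. If $\delta_0$ is small, Lemma 6.4 improves this bound to $\delta/4$. In particular $\varphi$ has a limit at $s_*$.

Near $s_*$, equation (6.2) has the form $\varphi(s)=\mathcal K(s,\varphi(s))$. The map $\mathcal K$ is smooth, because the values at $s-h$ and $s-2h$ are known and smooth. Its derivative $\mathcal K'$ at $(s_*,\varphi(s_*))$ is bounded from $\mathcal X'$ to $\mathcal X$. We claim that $1-\mathcal K'$ is invertible on $\mathcal X$.

Let $\lambda\in[0,1]$, $u-\lambda\mathcal K'u=u_0$, and $y=u-u_0$. We differentiate (6.1) and use the forms from Lemma 6.4 for $i\ge1$. This gives
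$$\mathfrak c(y,\zeta)+(1-m)(y,\zeta)+\frac\lambda{h^2}\mathfrak a(u,\zeta)+\frac\lambda h\big(\mathfrak b(\zeta,u)-\mathfrak b(u,\zeta)\big)=\mathfrak r(\zeta),$$
$$|\mathfrak r(\zeta)|\le C\delta(\|y\|_V+\|u\|_V)\|\zeta\|_V+C\lambda h^{-1}\|u\|_{L^2}\|\zeta\|_{L^2}.$$
Insert $u=y+u_0$ and $\zeta=y$. The terms $\mathfrak b(y,y)$ cancel, and for small $\delta$ and $h$ we obtain $\|y\|_V\le C_h\|u_0\|_V$. By (2.2),
$$\|y\|_{\mathcal X}\le C_h\|u\|_{\mathcal X'}\le\tfrac12\|y\|_{\mathcal X}+C_h\big(\|y\|_V+\|u_0\|_{\mathcal X}\big).$$
Thus $\|u\|_{\mathcal X}\le C_h\|u_0\|_{\mathcal X}$ uniformly in $\lambda$, and the method of continuity proves the claim.

By the implicit function theorem, $\varphi$ extends smoothly beyond $s_*$, and the bound $\delta/2$ persists for a short time. So (6.2) has a solution $\varphi_h$ on $\mathbb R$ with $\|\varphi_h\|_{C^{j_0}\mathcal X}\le C\|f\|_{C^{l_0}\mathcal Y}$.

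By induction, Lemma 6.4 bounds $\varphi_h$ in every $C^j\mathcal X$ as $h\to0$. Along a subsequence, $\varphi_h$ and $\mathcal W\varphi_h$ converge with all $s$-derivatives in $C^1_{loc}$. The limit has the same bounds and satisfies $\mathcal E(\varphi)=f$ and (VC). ∎

### 6.3 Uniqueness and Regularity

**Lemma 6.5 (Domain of dependence).** *There is $c\ge1$ with the following property. Let $\varphi,\tilde\varphi\in C^2([s_0,s_1];\mathcal X')$, $s_0\ge-1$, have $C^1\mathcal X'$ norms at most $\delta$. Let $\chi(s,r)\ge0$ be bounded, Lipschitz and independent of $r$ on $\Gamma_1$, with*
$$\chi(s_1,\cdot)=0,\qquad-\partial_s\chi\ge c|\nabla\chi| .$$
*Assume that $\varphi$ and $\tilde\varphi$ have the same values and $s$-derivatives at $s_0$ where $\chi>0$, and that $\mathcal E(\varphi)-\mathcal E(\tilde\varphi)$ vanishes on all $\chi\zeta$. Then $\varphi=\tilde\varphi$ on $\{\chi>0\}$. If $\nabla\chi=0$ on the support of $B$, one may take $c=1+C\delta$.*

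*Proof.* Put $u=\varphi-\tilde\varphi$ and $\hat\chi=e^{-\lambda s}\chi$. We test the difference of the equations (4.2) with $\xi=\mathcal W(\hat\chi u_s)=\hat\chi\mathcal Wu_s$. No boundary terms in $s$ occur. Set
$$\mathsf e=\tfrac12\big((1-|B|^2)u_s^2+|\nabla u|^2+u^2\big).$$
After an integration by parts in $s$, the linear terms equal
$$\iint-\hat\chi_s\,\mathsf e+u_s(\nabla u+Bu_s)\cdot\nabla\hat\chi+O(\hat\chi\,\mathsf e).$$
Here $|u_s(\nabla u+Bu_s)|\le c_0\mathsf e$, with $c_0=1$ where $B=0$.

The difference of the non-linear terms is $\bar K^{\mu\mu'}q_{\mu'}(\mathcal Wu)$, where $\bar K$ is a mean of Hessians. It is symmetric, of size $O(\delta)$, and has a bounded $s$-derivative. Moreover,
$$q_\mu(\xi)=\hat\chi\,\partial_sq_\mu(\mathcal Wu)+O\big((|\hat\chi_s|+|\nabla\hat\chi|)\,|\mathcal Wu_s|\big).$$
We integrate by parts in $s$ and use the weighted bounds of Lemma 3.1(3). The non-linear terms are then at most
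$$C\delta\iint(|\hat\chi_s|+|\nabla\hat\chi|)\,\mathsf e+C\iint\hat\chi\,\mathsf e .$$
Now $-\hat\chi_s\ge c|\nabla\hat\chi|+\lambda\hat\chi$. If $c(1-C\delta)\ge c_0+C\delta$, we conclude that $(\lambda/2-C)\iint\hat\chi\,\mathsf e\le0$. Taking $\lambda$ large finishes the proof. ∎

**Lemma 6.6 (From the equation to the geometric problem).** *Let $\varphi$ be as in Proposition 6.1 and let $R\ge3$. Assume that for $s\ge0$ the source $f$ vanishes on all functions supported in $\Gamma_R$. Then on $s\ge0$, $r<R-1$, the map $X_\varphi$ is of class $\mathcal A$ and satisfies (1.1) and (AC).*

*Proof.* *Regularity.* Take a small ball in $\Gamma_R$, away from $o$ in case (T). Let $U$ collect the values of $\varphi$ on this ball and on its mirror images, if it has any. There $\mathcal W$ is the sum of a pointwise linear map of $U$ with smooth coefficients and an operator with a smooth kernel. The second part turns $\varphi$ into a smooth function of $(s,\sigma)$. Applied to the test function, it produces a smooth right-hand side. Hence $U$ solves a local system
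$$-\operatorname{div}A(s,\sigma,U,U_s,\nabla U)=A_0(s,\sigma,U,U_s,\nabla U,U_{ss},\nabla U_s).$$
The functions $A,A_0$ are smooth, and $\partial A/\partial\nabla U$ is close to the identity. On a junction we have the Dirichlet condition $\sum\gamma^iU^i=0$ and natural conditions for the other components.

Suppose that all $\partial_s^kU$ lie in $C^{l,\alpha}$, which is true for $l=1$. We apply the Schauder estimates to the system, and then successively to its $s$-derivatives. This shows that all $\partial_s^kU$ lie in $C^{l+1,\alpha}$. So $U$ is smooth.

Near $o$ in case (T), let $\varphi_1(s)$ be the Taylor polynomial of degree one of $\varphi(s)$ at $o$. On a fixed annulus the functions $\rho^{-1-\alpha}(\varphi-\varphi_1)(s,\rho\,\cdot)$ are bounded in $C^{1,\alpha}$, together with all $s$-derivatives. By (VC) we may replace $\Phi$ by $\Phi-\Phi(o)$ in the equation.

Since $\mathcal W\varphi_1$ is affine near $o$, the rescaled flux $\rho^{-\alpha}(\Phi-\Phi(o))(\rho\,\cdot)$ depends on these functions with bounds that are uniform in $\rho$. So they solve systems of the above form with uniform bounds. The same argument gives $|\partial_s^k\nabla^j\varphi|\le Cr^{1+\alpha-j}$ for $j\ge2$, and likewise for $\mathcal W\varphi$. Thus $X_\varphi\in\mathcal A$ for $r<R$.

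*Stationarity.* We can now integrate (4.2) by parts. On $\Gamma_{R-1}$ it takes the form $\int\mathfrak m_s(\xi(s))\,ds$ with finite vector measures $\mathfrak m_s$. They consist of a multiple of the mean curvature vector, which is $O(r^{\alpha-1})$, and a multiple of $\sum\gamma^i\nu^i$ on the junctions. There is no atom at $o$, because the fluxes are bounded. So $\mathfrak m_s$ annihilates matching fields tangent to the faces of the image. By the equation it also annihilates all $\mathcal W\zeta$.

Let $\xi$ be a matching Lipschitz field supported in $\Gamma_{R-1}$. Then $\eta=\xi-\mathcal W(N\cdot\xi)$ is supported in the same set and is tangent to the faces of $\mathbb R\times\mathbf C$. Hence $\eta+\eta^\mu p_\mu$ is matching and tangent to the faces of the image. It follows that
$$|\mathfrak m_s(\xi)|=|\mathfrak m_s(\eta)|=|\mathfrak m_s(\eta^\mu p_\mu)|\le C\delta\,\|\mathfrak m_s\|\,\|\xi\|_{L^\infty}.$$
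Taking the supremum over $\xi$ gives $\mathfrak m_s=0$. ∎

### 6.4 Proof of the Main Results

**Lemma 6.7 (Attaining the data).** *Let $R\in\{3,\infty\}$. Let $\varphi^a\in C^\infty(\mathbb R;\mathcal X)$ be supported in $[-\frac18,\frac18]\times\Gamma_7$ and small in $C^{l_0+3}\mathcal X$. Assume that near $s=0$ the map $X_{\varphi^a}$ parametrizes a compatible datum over $\Gamma_{R+1}$. Then there is $\varphi\in C^\infty(\mathbb R;\mathcal X)$ with the following properties.*

1. *$\|\varphi\|_{C^2\mathcal X}\le C\|\varphi^a\|_{C^{l_0+3}\mathcal X}$, and $\varphi-\varphi^a$ vanishes to infinite order at $s=0$.*
2. *$X_\varphi$ is a solution for $s\ge0$, $r<R-1$.*
3. *For $s\le0$, $\varphi$ is supported in $[-\frac18,0]\times\Gamma_7$. For $s\ge0$ it is supported in $r\le R_1+c(s+1)$. Here $R_1$ is fixed, and $c\to1$ as $\varphi^a\to0$.*

*Proof.* In case (T), $\Psi$ is bounded by the limits of $|\sum\gamma^i\nu^i|$ at the quadruple point. So it vanishes to infinite order at $s=0$, and by Lemma 6.2 the same is true for $\ell-\theta'$. We add the linear function $\ell-\theta'$, cut off near $o$, to $\varphi^a$. This does not change the values at $o$, and the result $\varphi^b$ satisfies (VC) for all $s$. In the other cases we put $\varphi^b=\varphi^a$. By Lemma 3.1(4), $\mathcal E(\varphi^b)$ lies in $C^\infty(\mathbb R;\mathcal Y)$ and is small in $C^{l_0}\mathcal Y$.

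Let $\chi(r)$ equal one on $\Gamma_3$ and be supported in $\Gamma_4$ if $R=3$, and let $\chi=1$ if $R=\infty$. The functional $\mathcal E(\varphi^a)$ is a first variation of the datum. By the compatibility conditions, $\mathcal E(\varphi^b)(\chi\zeta)$ therefore vanishes to infinite order at $s=0$ for each Lipschitz $\zeta\in V$. These $\zeta$ are dense in $V$. Hence
$$f(\zeta)=\mathcal E(\varphi^b)(\zeta)-\mathbf 1_{\{s>0\}}\,\mathcal E(\varphi^b)(\chi\zeta)$$
is smooth and small with values in $\mathcal Y$. Let $\varphi$ be given by Proposition 6.1.

Lemma 6.5 on $[-1,0]$ with the weight $-s$ gives $\varphi=\varphi^b$ for $s\le0$. This proves 1 and the first part of 3. Lemma 6.6 gives 2. For the rest of 3, choose $R_1\ge8$ such that $\Gamma_{R_1}$ contains the support of $B$. Then compare $\varphi$ with $0$ on $[-1,s_1]$, for any $s_1$, using the weight
$$(s_1-s)\min\{1,(r-R_1-c(s+1))_+\}.\qquad∎$$

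*Proof of Theorem 3.4.* *Step 1: localization.* Let $p$ be a point of the initial slice. The differential of a chart at $p$ is piecewise linear, and it maps the product of a line and a model cone onto the tangent cone. Choose a Lorentz frame whose time axis is tangent to all faces at $p$. In this frame the tangent cone is $\mathbb R\times\mathbf C$, and $\mathbf C$ is balanced by (AC).

Let $\mathbf e$ be the future unit normal of the initial hyperplane. Translate so that $p$ has the coordinates $\tilde t=1$, $x=0$. Composing the chart with the inverse of its differential preserves the class $\mathcal A$. It gives a chart $(\tilde t,x+w_0(\tilde t,x))$, where $w_0$ and $dw_0$ vanish at $p$. The dilations
$$\lambda^{-1}w_0\big(1+\lambda(\tilde t-1),\lambda x\big)$$
are $O(\lambda^\alpha)$ in every $\mathcal A^l$ norm on bounded sets. We fix a small $\lambda$. Then we cut off the corresponding $\eta$ outside $[-\frac18,\frac18]\times\Gamma_6$, leaving it unchanged on $[-\frac1{16},\frac1{16}]\times\Gamma_5$. Lemma 3.2 gives a small $\varphi^a$ which represents the cluster over $\Gamma_4$ near $s=0$.

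For the datum $M_0$, Lemma 6.7 with $R=3$ now yields a solution near $p$ with the correct Cauchy data.

*Step 2: local uniqueness.* Two solutions with the same Cauchy data near $p$ have the same tangent cone at $p$. Step 1, applied for $s\ge0$, represents them by small functions $\varphi$ and $\tilde\varphi$. Both solve $\mathcal E=0$ on $\Gamma_4$ for small $s\ge0$. Let $w$ and $\tilde w$ be their displacements in the coordinate $y$.

For $y\in\Gamma_3$ there is $y'$ on the same face with $y'+w(y')=y+\tilde w(y)+o(s)$. Since $w$ has Lipschitz constant $O(\delta)$, we get $|y'-y|\le C|w-\tilde w|(y)+o(s)$. Taking normal components,
$$|N\cdot(w-\tilde w)|(y)\le C\delta\,|w-\tilde w|(y)+o(s).$$
By Lemma 3.1, $\|w-\tilde w\|_{L^\infty(\Gamma_3)}\le C\|N\cdot(w-\tilde w)\|_{L^\infty(\Gamma_3)}$. Hence $\varphi-\tilde\varphi=o(s)$ on $\Gamma_3$.

We apply Lemma 6.5 with the weight $(s_1-s-(r-1)_+/c)_+$ and small $s_1$. It shows that the two solutions coincide near $p$. This step does not use (3.2).

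*Step 3: gluing.* Cover the initial slice by finitely many open sets $U_a'\Subset U_a$, with solutions $M_a$ in $U_a\cap\{t\ge0\}$. By Step 2 and compactness, $M_a$ and $M_b$ agree in $U_a'\cap U_b'$ for $0\le t\le T$ if $T$ is small. They therefore define a solution with compact slices.

Finally, suppose that two solutions agree up to a time $t_0$. Then they have the same Cauchy data at $t_0$. By Step 2 and compactness they agree beyond $t_0$. This proves uniqueness. ∎

*Proof of Theorem 3.5.* We may assume $\varepsilon<\frac{n-1}4$. After a dilation and a translation, the data lie on $t=1$ and $w_0$ is supported in $|x|\le\frac14$. We take $\mathbf e=\partial_t$, so that $\mathcal W\varphi$ has no time component, and we take $\kappa>1$ close to $\frac{n+1}2$. We cut off the datum in $s$ only, and apply Lemma 3.2 and Lemma 6.7 with $R=\infty$.

Since $G(\lambda)\le\lambda$, we have $t\ge e^s$, with equality on $\Gamma_8$. So the region $\{s\ge0\}$ lies in $\{t\ge1\}$, and $\varphi$ vanishes on $\{s<0,\ t\ge1\}$. For bounded $t$, the support of $\varphi$ is a compact subset of the open light cone by Lemma 6.7(3). We extend $w=\tau^{1-\kappa}\mathcal W\varphi$ by zero. Then $(t,x+w)$ is of class $\mathcal A$, satisfies (1.1) and (AC) for $t\ge1$, and has the given Cauchy data.

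Outside a compact part of $\Gamma$, the field $\mathcal W\varphi$ is a combination of the constant vectors $N^i$ and $\nu^i$. The coefficients and their first derivatives are $O(\delta)$. The Cartesian directions have frame components of size $O(\cosh r)=O(t/\tau)$. In Euclidean norms we therefore get
$$|w|\le C\delta\,\tau^{1-\kappa},\qquad|\partial w|\le C\delta\,t\,\tau^{-1-\kappa}.$$
For $|x|\le t/2$ we have $\tau\ge t/2$, which gives the interior estimate.

On the support of $w$ we have $\cosh r\le C\tau^c$, that is, $t\le C\tau^{1+c}$. Hence
$$|w|\le C\delta\,t^{\frac{1-\kappa}{1+c}},\qquad|\partial w|\le C\delta\,t^{1-\frac{1+\kappa}{1+c}}.$$
Both exponents tend to $-\frac{n-1}4$ as $\kappa\to\frac{n+1}2$ and $c\to1$. So we first fix $\kappa$ and then choose $\delta_1$ small. In particular $\partial w$ is uniformly small, and $(t,x+w)$ is a bi-Lipschitz timelike chart for all times.

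Uniqueness follows from Step 2 of the preceding proof as before, because two competing solutions can differ only in a compact set during a bounded time interval. ∎
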